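\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inv}[theorem]{Invariant}
\newcommand{\load}{\operatorname{load}}
\newcommand{\poly}{\operatorname{poly}}

\title{Orienting Fully Dynamic Graphs\\ in $\poly(\log\log n)$ Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dynamic edge orientation problem asks to direct the edges of an $n$-vertex graph, under edge insertions and deletions, so that every out-degree stays proportional to a bound $\alpha$ on the arboricity. Brodal and Fagerberg (1999) achieved logarithmic amortized update time and asked for worst-case bounds. The amortized time has recently dropped far below $\log n$. The worst-case time for out-degree $O(\alpha)$ has remained $O(\log^3 n\log\alpha)$, and even for forests nothing better than $O(\log n)$ was known.

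We give a randomized algorithm with out-degree $O(\alpha)$ and \emph{worst-case} update time $O((\log\log n)^7)$, for every $\alpha$. The bounds hold with high probability against an oblivious adversary. The algorithm repairs the orientation by random walks that are suspended long before they finish, and it detects in sublinear time the places where suspended walks are likely to accumulate. As an application, we maintain a maximal matching in planar graphs, and in all graphs of bounded arboricity, in $\poly(\log\log n)$ worst-case time per update.
\end{abstract}

\section{Introduction}

A \emph{$c$-orientation} of an undirected graph gives each edge a direction so that no vertex has more than $c$ outgoing edges. It lets a vertex of large degree behave like one of small degree. The vertex sends its changes along its few outgoing edges, and the rest of its neighbors send their changes to it. This idea underlies dynamic data structures for adjacency queries~\cite{BF99,Kow07}, maximal matching~\cite{NS13}, matrix by vector multiplication~\cite{KKPS14}, and many other problems.

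\paragraph{Dynamic Graphs.}
We consider a simple graph on $n$ fixed vertices that starts empty and undergoes edge insertions and deletions. After each update the algorithm may \emph{flip} edges to keep the out-degrees small. We want every single update to be fast, since a long update delays each application built on the orientation.

\paragraph{Arboricity.}
The \emph{arboricity} of a graph is the least number of forests that cover its edges. By the theorem of Nash-Williams~\cite{NW64}, it equals $\max_U\lceil |E(U)|/(|U|-1)\rceil$ over vertex sets $U$ with $|U|\ge2$. A graph of arboricity $\alpha$ has an $\alpha$-orientation, obtained by rooting each tree, and it has no $(\alpha-2)$-orientation. Thus out-degree $O(\alpha)$ is the natural target. Planar graphs, and graphs that exclude a fixed minor, have constant arboricity.

\subsection{Main Result}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that is given $n$ and $\alpha$, and has the following guarantee. Fix any sequence of $\poly(n)$ updates during which the arboricity is at most $\alpha$. With high probability, throughout the sequence,
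\begin{itemize}
\item the maximum out-degree is $O(\alpha)$, and
\item every insertion and every deletion takes $O((\log\log n)^7)$ time.
\end{itemize}
\end{theorem}

The orientation is kept explicitly, so the time bound also bounds the number of flips per update. Initialization takes $\alpha n\log^{O(1)}n$ time and space, and each update allocates $O((\log\log n)^7)$ further words. We have not optimized the exponent or the constants, and the constants are very large.

\subsection{Comparison with Previous Work}

Brodal and Fagerberg~\cite{BF99} obtained out-degree $O(\alpha)$ with $O(\log n)$ amortized flips, and other trade-offs were found in~\cite{Kow07,HTZ14}. Hiken and Wein~\cite{HW26} recently reduced the amortized time to $O(\alpha\log\log n)$. Dhulipala~\cite{Dhu26} obtained $O(\log\log n)$, and Marques Domingues, Erman, Nguyen and Solomon~\cite{MENS26} obtained any fixed iterated logarithm. Constant amortized time is impossible~\cite{LB26}.

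The first worst-case bounds are due to Kopelowitz, Krauthgamer, Porat and Solomon~\cite{KKPS14}. The table lists them together with later results. Here $\log^{(k)}$ is the $k$-fold logarithm, for any constant $k$.

\begin{center}
\begin{tabular}{lll}
\hline
Reference & Out-degree & Worst-case update time\\
\hline
\cite{KKPS14} & $O(\alpha+\log n)$ & $O(\alpha(\alpha+\log n))$\\
\cite{BB20} & $O(\alpha+\log n)$ & $O(\log n)$\\
\cite{BB20} & $O(\alpha\log^2 n)$ & $O(1)$\\
\cite{MENS26} & $O(\alpha+\log n)$ & $O(\min\{\alpha,\log n\}+\log^{(k)}n)$\\
\cite{CR22} & $O(\alpha)$ & $O(\alpha^2\log^3 n)$\\
\cite{CCH24} & $O(\alpha)$ & $O(\log^3 n\log\alpha)$\\
\cite{MNS26}, $K_{2,t}$-minor-free graphs & $O(t)$ & $O(\log n)$, randomized\\
Theorem~\ref{thm:main} & $O(\alpha)$ & $O((\log\log n)^7)$, randomized\\
\hline
\end{tabular}
\end{center}

In each earlier row, either the out-degree or the time is at least logarithmic. For insertions only, and in forests, Bender et al.~\cite{BKK21} achieved out-degree $3$ with $O(\log\log n)$ flips per insertion, but in $O(\log n\log\log n)$ time. Marques Domingues, Nguyen and Solomon~\cite{MNS26} asked whether constant out-degree can be maintained in $O(\log n)$ worst-case time for all graphs of constant arboricity. Theorem~\ref{thm:main} gives an exponentially smaller bound.

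Our guarantee is weaker in one respect. The update sequence must not depend on the random choices of the algorithm, whereas the other algorithms in the table are deterministic or tolerate an adaptive adversary. We do not know how to remove this assumption.

\subsection{Our Techniques}

A vertex with too many outgoing edges can flip a random one and pass the problem to a neighbor. This is the random walk rule studied in~\cite{MNS26}, and we picture the excess as a \emph{token} that walks until it finds room. The nearest room may be $\log n$ edges away. So we stop the walk after $\poly(\log\log n)$ steps and let the token \emph{sleep} where it is. Truncated walks also appear in~\cite{BKK21}. The difficulty is to keep sleeping tokens from piling up. There are $\log n$ time scales on which they may do so, and we cannot afford even one operation per update for each scale. Three ideas overcome this.

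First, we change the state space of the walk. Every edge carries a fractional orientation, as in~\cite{SW20,CR22,CCH24}, and also a \emph{rank} that limits how many edges can bring tokens to any one place. In the resulting directed graph, in-degrees are at most a constant times out-degrees. Together with sparsity, this makes walks spread out exponentially fast.

Second, the spreading bound applies to a period of time only if the walk ends along edges that were not touched earlier in the period. A token that used recently touched edges gets a correspondingly early deadline for resuming its walk. We show that one queue meets the deadlines of all time scales. Here, following~\cite{BF99}, the analysis compares the algorithm with an offline orientation.

Third, even well-spread walks may converge on a few places. These are exponentially rare, and an \emph{audit} finds all of them in time that is smaller than the length of the period by a polylogarithmic factor. Hence we can audit every scale. The audit combines forward and backward walks, in the spirit of sublinear algorithms for random walk probabilities~\cite{BBCT12,BL15}.

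These ideas handle graphs of polylogarithmic degree. A greedy procedure, modeled on that of Berglin and Brodal~\cite{BB20}, reduces the general case to this one.

\subsection{Selected Applications}

The following results hold with high probability for any fixed sequence of $\poly(n)$ updates. They are proved in Appendix~\ref{app}.

\begin{theorem}[Maximal matching]\label{thm:matching}
A maximal matching of a fully dynamic graph of arboricity at most $\alpha$ can be maintained in $O(\alpha+(\log\log n)^7)$ worst-case time per update.
\end{theorem}

The previous worst-case bound for sparse graphs is $O(\alpha+\log n)$, which is deterministic~\cite{BB20}.

\begin{theorem}[Matrix by vector multiplication]\label{thm:matrix}
Let $A$ be a symmetric $n\times n$ matrix whose off-diagonal nonzeros form a graph of arboricity at most $\alpha$, and let $x$ be a vector. In the worst case, an entry of $A$ can be changed in $O((\log\log n)^7)$ time, and an entry of $x$ can be changed, or an entry of $Ax$ reported, in $O(\alpha)$ time.
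\end{theorem}

\subsection{Preliminaries}

We use a word RAM that can draw a uniform integer from a given range in constant time. A deletion supplies a pointer to the edge; otherwise, finding the edge costs an extra $O(\alpha)$ time. A pair of vertices that is deleted and inserted again counts as a new edge.

Logarithms are in base 2, and $\ell:=\lceil\log n\rceil$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. Hidden constants depend on $c$ and on the exponent of the number of updates. We take union bounds over polynomially many events without comment, and we assume that $n$ is sufficiently large.

We use two known results on orientations.

\begin{lemma}[Chekuri et al.~\cite{CCH24}]\label{lem:small}
There is a deterministic algorithm that maintains an $O(\alpha)$-orientation of a fully dynamic $N$-vertex graph of arboricity at most $\alpha$ in $O(\log^4N)$ worst-case time per update.
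\end{lemma}

\begin{lemma}[from Dhulipala~\cite{Dhu26}]\label{lem:offline}
Let $\delta:=5\alpha$. There is an integer $\rho=O(\log\log n)$ such that, for any $t$ consecutive updates that keep the arboricity at most $\alpha$, the $t+1$ graphs involved have $\delta$-orientations with at most $\rho t$ flips in total between consecutive ones.
\end{lemma}

\begin{proof}
Proposition~3 of~\cite{Dhu26} gives $4\alpha$-orientations with $O(t\log\log n)$ flips for any $t$ such updates that start from the empty graph. Give a fixed $\alpha$-orientation to the edges that are present throughout. The other edges are described by at most $2t$ updates from the empty graph, so the proposition applies to them.
\end{proof}

All our concentration bounds are instances of the following standard fact.

\begin{lemma}\label{lem:conc}
Let $X_1,X_2,\ldots$ be $0/1$ variables, and let $p_i$ be the probability that $X_i=1$ given the history before $X_i$. Then w.h.p., for all $t$,
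\[
\tfrac12\sum_{i\le t}p_i-O(\ell)\ \le\ \sum_{i\le t}X_i\ \le\ 2\sum_{i\le t}p_i+O(\ell).
\]
\end{lemma}

\begin{proof}
Both $\exp\sum_{i\le t}(X_i-2p_i)$ and $\exp\sum_{i\le t}(p_i/2-X_i)$ are nonnegative supermartingales that start at $1$. Each ever exceeds $n^c$ with probability at most $n^{-c}$.
\end{proof}

Finally, a memory cell can store all its past values so that a write takes $O(1)$ time, and reading the value at any given earlier moment takes $O(\ell)$ time. For this we keep the values in a stack with jump pointers~\cite{DSST89,Mye83}.

\section{An Invariant for Bounding the Out-degree}\label{sec:inv}

In this section and the next we assume that $\alpha=O(\ell)$ and that all degrees are at most $D:=\ell^3$. Define
\[
K:=2^7,\qquad \Delta:=K^{10}\alpha,\qquad \lambda:=K^{-5},\qquad \varepsilon:=K^{-9}.
\]
Let $j$ be the least integer with $K^j\ge\ell^{31}$, and let $L:=3j$. Then $L=\Theta(\log\log n)$ and $2^L\ge D$. Note also that $8\delta/\Delta\le\varepsilon$.

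\paragraph{Shares, ranks and nodes.}
Every edge $e=uv$ has nonnegative integer \emph{shares} $s_u(e)$ and $s_v(e)$ with sum $2L+1$, and a \emph{rank} $r(e)\in\{0,\ldots,L\}$. The endpoint with the larger share \emph{owns} the edge, and the edge is directed out of its owner. Every vertex $v$ has $L+1$ \emph{nodes}, each with a load and a capacity.
\begin{itemize}
\item The \emph{main node}, also denoted $v$, has capacity $\Delta L$. An edge $e$ at $v$ contributes $s_v(e)+r(e)$ to its load if $v$ owns $e$, and $s_v(e)$ otherwise. A contribution is at most $3L+1\le4L$.
\item For $0\le i<L$, the \emph{counter} $(v,i)$ has capacity $c_i:=2^{i+2}\Delta$. Its load is the number of edges at $v$ that are owned by $v$ or have rank at most $i$.
\end{itemize}
A node is \emph{full} if its load is at least its capacity, and \emph{overloaded} if its load is larger than its capacity.

\paragraph{Moves.}
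A \emph{move} changes one edge $e=uv$. Suppose that $u$ owns $e$, and let $r=r(e)$. The following moves are available.
\begin{enumerate}
\item If $r>0$, decrement the rank. This is a move from $u$ to $(v,r-1)$. If $r=0$, transfer one share from $u$ to $v$. This is a move from $u$ to $v$.
\item If $s_v(e)>0$, transfer one share from $v$ to $u$. This is a move from $v$ to $u$.
\item If $r<L$, increment the rank. This is a move from $(v,r)$ to $u$.
\end{enumerate}
A move from $y$ to $z$ lowers the load of $y$ by one, raises the load of $z$ by one, and changes no other load. In particular, ownership changes only at rank $0$, when the edge is counted by all counters of both endpoints.

For an endpoint $w$ of $e$, let $\phi_w(e):=s_w(e)+r(e)$ if $w$ owns $e$, and $\phi_w(e):=s_w(e)-r(e)$ otherwise. This number lies in $[-L,3L+1]$. A move of $e$ from a node of $w$ to a node of $w'$ lowers $\phi_w(e)$ by one and raises $\phi_{w'}(e)$ by one.

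Excess load is accounted for by \emph{tokens}, which are placed on nodes.

\begin{inv}\label{inv}
The load of each node is at most its capacity plus the number of its tokens. A main node has at most $4L+2$ tokens, and a counter has at most two.
\end{inv}

Every move will carry a token with it, and tokens will be discarded only at nodes that are not overloaded. Both operations preserve the first part of the invariant.

\begin{lemma}\label{lem:out}
If Invariant~\ref{inv} holds, then every out-degree is at most $2\Delta$.
\end{lemma}

\begin{proof}
A main node has load at most $2\Delta L$, and each owned edge contributes more than $L$.
\end{proof}

\paragraph{The move graph.}
The \emph{move graph} is a directed multigraph on the nodes, in which each available move is represented by parallel \emph{arcs}. A move from a main node has as many arcs as its edge contributes to the load of that node. A move from a counter has $4L$ arcs. Thus an edge has at most $12L$ arcs, and at most $4L$ of them leave any one node. Let $b(y):=40\Delta L$ for a main node $y$, and $b(y):=12Lc_i$ for a counter $y=(v,i)$. In both cases $b(y)\ge40\Delta L$.

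A \emph{pick} at a full node $y$ is a uniformly random arc leaving $y$, where the arcs of one specified edge may be excluded.

\begin{lemma}\label{lem:deg}
If Invariant~\ref{inv} holds, then at most $b(y)$ arcs enter $y$ and at most $b(y)$ arcs leave $y$. A pick at a full node $y$ equals a given arc with probability at most $K/b(y)$, and belongs to a given edge with probability at most $8/\Delta$.
\end{lemma}

\begin{proof}
The number of arcs leaving a main node $v$ equals its load, which is at most $2\Delta L$. The moves into $v$ come from owned edges, at most two each, and from other edges of rank $0$, one each. They give at most $4L(4\Delta+c_0+2)\le40\Delta L$ arcs. If $v$ is full, a pick has at least $\Delta L-4L\ge\Delta L/2$ choices.

The moves out of $(v,i)$ come from the edges of rank $i$ at $v$ that $v$ does not own. The moves into it come from such edges of rank $i+1$. Each kind has at most $2c_i+2$ edges; for rank $L$ we use $D\le2c_{L-1}$. If $(v,i)$ is full, there are at least $c_i/2-2$ edges of the first kind. This follows from Lemma~\ref{lem:out} for $i=0$, and from the load of $(v,i-1)$ for $i>0$. So a pick has at least $4L(c_i/2-3)\ge Lc_i$ choices. The claims follow.
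\end{proof}

Let $a(y,z)$ be the number of arcs from $y$ to $z$, and define a matrix $N$ on the nodes by $N(y,z):=a(y,z)/\sqrt{b(y)b(z)}$. Define a matrix $P$ on the arcs by $P(a,a'):=1/b(y)$ if $a$ enters $y$ and $a'$ leaves $y$, and $P(a,a'):=0$ otherwise. By Lemma~\ref{lem:deg}, all row sums and column sums of $P$ are at most $1$. We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm.

\begin{lemma}\label{lem:norm}
If Invariant~\ref{inv} holds, then $\|N\|\le\lambda$, and $\|P^i\|\le\lambda^{i-1}$ for all $i\ge1$.
\end{lemma}

\begin{proof}
Fix an $\alpha$-orientation of the graph and nonnegative vectors $f,g$. Consider first the arcs $y\to z$ whose edge is directed out of the vertex of $y$. At most $4L\alpha$ of these leave any node. By Cauchy--Schwarz, summing over these arcs,
\[
\sum\frac{f(y)g(z)}{\sqrt{b(y)b(z)}}\le\Big(\sum\frac{f(y)^2}{b(y)}\Big)^{1/2}\Big(\sum\frac{g(z)^2}{b(z)}\Big)^{1/2}\le\sqrt{\frac{4L\alpha}{40\Delta L}}\,\|f\|\|g\|.
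\]
At most $8L\alpha$ of the remaining arcs enter any node, so they satisfy the same bound with $8$ in place of $4$. Adding the two bounds gives $\|N\|\le\sqrt{\alpha/\Delta}=\lambda$.

Let $U(a,y):=b(y)^{-1/2}$ if $a$ enters $y$, and $V(y,a):=b(y)^{-1/2}$ if $a$ leaves $y$, with all other entries zero. Then $P=UV$, $N=VU$ and $\|U\|,\|V\|\le1$. Hence $P^i=UN^{i-1}V$ has norm at most $\lambda^{i-1}$.
\end{proof}

\paragraph{Trips.}
A token at an overloaded node travels by making a \emph{trip}. It first walks in the move graph by repeated picks, without changing any edge. It maintains the path obtained from the walk by erasing loops as they form, and each pick excludes the edge of the last arc of this path. The walk stops when it reaches a node that is not full, or when a prescribed number of picks has been made. The token then executes the moves of the loop-erased path. If the last node was not full, the token is discarded.

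These moves can be executed in order because they belong to distinct edges. Indeed, all arcs of an edge meet the main node of its owner. So two of them on a simple path would be consecutive, which the picks rule out.

A \emph{step} is a trip limited to one pick. A \emph{complete trip} has no limit.

\begin{lemma}\label{lem:trip}
For $i\ge1$, pick number $i+1$ of a trip equals a given arc with probability at most $K^{5-4i}$. W.h.p., a complete trip makes $O(\ell)$ picks.
\end{lemma}

\begin{proof}
Given the first pick $a$, pick number $i+1$ equals $a'$ with probability at most $K^iP^i(a,a')\le K^i\lambda^{i-1}=K^{5-4i}$. For the second claim, sum over the polynomially many arcs $a'$.
\end{proof}

\section{Worst-case Algorithm for Small Degrees}\label{sec:small}

We use the following further parameters:
\[
T:=K^{6j}=\log^{O(1)}n,\qquad B:=L^3T,\qquad p:=L^{-2},\qquad m:=\lfloor\log L\rfloor-3,\qquad \eta:=D^{-4}.
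\]
Split the updates into batches of $T$, and let $G_t$ be the graph after batch $t$. \emph{Round $t$} of the algorithm turns $G_{t-1}$ into $G_t$. We will show that w.h.p.\ every round takes $O(TL^6)$ time. In Section~\ref{sec:concl} we spread this time over the next batch.

\subsection{Insertions and Deletions}

A deleted edge is simply removed, which only lowers loads. A new edge gets rank $L$ and gives all its shares to one endpoint $u$. This adds $3L+1$ to the load of the main node $u$, and one to the load of each counter of $u$. We create one token for each of these units, at most $5L$ in all. Each token then makes an \emph{attempt}, described in Algorithm~\ref{alg:attempt}. The whole round is described in Algorithm~\ref{alg:round}.

\begin{algorithm}[ht]
\caption{{\sf Attempt}, for a given token}\label{alg:attempt}
\begin{algorithmic}[1]
\WHILE{the token exists and its node is overloaded}
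\STATE toss a coin that shows heads with probability $p$
\IF{tails}
\STATE make a step
\ELSE
\STATE \emph{launch} a trip of $m+2j+1$ picks, plus one more if the walk is then at a counter
\IF{the token was not discarded}
\STATE put it to sleep if fewer than $L$ tokens sleep at its node; otherwise make a complete trip
\ENDIF
\STATE return
\ENDIF
\ENDWHILE
\STATE discard the token if it still exists
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{{\sf Round}$(t)$}\label{alg:round}
\begin{algorithmic}[1]
\STATE remove the edges of $G_{t-1}$ that are not in $G_t$
\FOR{each edge of $G_t$ that is not in $G_{t-1}$}
\STATE insert the edge, create its tokens, and run {\sf Attempt} on each of them
\ENDFOR
\FOR{$B$ iterations}
\STATE wake a sleeping token of earliest deadline, if there is one, and run {\sf Attempt} on it
\ENDFOR
\STATE advance the audits (Section~\ref{sec:audit})
\end{algorithmic}
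\end{algorithm}

Every arc leaving a counter enters a main node, so tokens sleep only at main nodes. Hence a main node has at most $L$ sleeping tokens, $3L+1$ new tokens and one active token. A counter has at most one new token and one active token. Thus Invariant~\ref{inv} always holds. Also, a round has at most $2B$ attempts, and a launched trip has at most $L-2$ picks.

It remains to define deadlines. An edge is \emph{touched} when it is inserted, and at the end of every trip in which it is picked, even if the pick is erased. The \emph{final stretch} of a launched trip consists of its picks after the first $m$. The \emph{anchor} is pick number $m+2j+1$. Suppose that a token falls asleep in round $t$. Let $t'\le t$ be the last round in which an edge of its final stretch was touched before this trip. The token's \emph{deadline} is
\[
t+2^{\lceil\log(t-t'+1)\rceil}.
\]

For an interval $J$ of rounds, the \emph{snapshot} of $J$ is the move graph at the start of $J$. A pick during $J$ is \emph{$J$-fresh} if its edge was not touched between the start of $J$ and the start of the current trip. Such a pick is an arc of the snapshot. A final stretch is $J$-fresh if all its picks are.

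Call a round \emph{light} if it has at most $5B/p$ coin tosses, and at most $3BL$ picks in launched and complete trips. We will prove by induction that all rounds are light.

\subsection{Meeting the Deadlines}

For an interval $I=(t_0,d]$ of rounds, let $J$ consist of the rounds in $(2t_0-d,d]$. An attempt in $I$ \emph{succeeds} if its token is discarded, or falls asleep with a $J$-fresh final stretch.

\begin{lemma}\label{lem:progress}
W.h.p., the following holds for every $I$. If all rounds of $J$ are light and at least $Z:=B|I|$ attempts are made in $I$, then at least $Z/L$ of them succeed.
\end{lemma}

\begin{proof}
Call a coin toss \emph{hot} if at least $5\delta L$ earlier tosses in $I$ took place at nodes of the same vertex, and \emph{cold} otherwise. We first show that few launches are hot, and then that many cold launches succeed.

\emph{Hot launches.}
Apply Lemma~\ref{lem:offline} to the updates of $I$. This gives a $\delta$-orientation $O_t$ of $G_t$ for each $t\in I$, with at most $\rho T|I|$ flips in total. These orientations do not depend on our random choices. A step in round $t$ is \emph{wrong} if $O_t$ directs its edge out of the vertex where the step starts. Each step is wrong with probability at most $8\delta/\Delta\le\varepsilon$. By Lemma~\ref{lem:conc}, there are at most $10\varepsilon Z/p+O(\ell)$ wrong steps in $I$.

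For a vertex $u$, let $\Phi_u$ be the sum of $3L+1-\phi_u(e)$ over the current edges $e$ that $O_t$ directs out of $u$. Always $0\le\Phi_u\le5\delta L$. A step into a node of $u$ that is not wrong lowers $\Phi_u$ by one. The sum $\Phi_u$ can rise only in the following ways:
\begin{itemize}
\item by one, through a wrong step from $u$, or a move from $u$ in a launched or complete trip;
\item by at most $5L$, when an insertion or a flip of $O_t$ gives $u$ an outgoing edge.
\end{itemize}
Every toss at $u$ is the first of its attempt or follows a step into $u$. The number of hot tosses at $u$ is the excess of the number of tosses at $u$ over $5\delta L$. Summing over $u$, the number of hot tosses is at most
\[
2Z+2\big(10\varepsilon Z/p+O(\ell)\big)+3ZL+5L(\rho+1)T|I|\ \le\ Z/(8p).
\]
The four terms account for attempts, wrong steps, other moves, and insertions and flips. By Lemma~\ref{lem:conc}, at most $Z/3$ launches follow hot tosses.

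An attempt without a launch succeeds. So we may assume that there are fewer than $Z/6$ of these, and hence at least $Z/2$ cold launches.

\emph{Cold launches.}
Call the edges present at the start of $I$ \emph{old}, and fix a $\delta$-orientation of them. A pick at a node of $u$ is \emph{upward} if its edge is old and directed out of $u$. It is \emph{downward} if its edge is old and directed into $u$.

With probability at least $(1-\varepsilon)^m\ge2^{-m}\ge8/L$, a launched trip makes no upward pick among its first $m$. In that case the attempt succeeds, unless one of the following occurs:
\begin{enumerate}
\item[(a)] fewer than $m$ downward picks are followed by the pick of an edge that is not old;
\item[(b)] the first $m$ picks are downward, and some later pick is not $J$-fresh.
\end{enumerate}
The \emph{mass} of an event is the sum, over all cold launches, of its probability given the history before that trip. We bound the masses of (a) and (b). The bounds hold for every execution in which $J$ is light.

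Each vertex is the start of at most $5\delta L$ cold launches. At most $\delta^i$ sequences of $i$ downward edges end at a given vertex, and a trip follows each of them with probability at most $(8/\Delta)^i$. Therefore, for each vertex $u$,
\begin{equation}\label{eq:down}
\text{the mass of reaching $u$ by $i$ downward picks is at most }5\delta L\varepsilon^i.
\end{equation}
A new edge therefore contributes at most $2\sum_{i\ge0}5\delta L\varepsilon^i\cdot8/\Delta\le L$ to the mass of (a). So this mass is at most $LT|I|=Z/L^2$.

For (b), let $\mu_i(y)$ be the mass of reaching node $y$ by $m$ downward picks followed by $i$ picks that are $J$-fresh. Put $f_i(y):=\mu_i(y)/\sqrt{b(y)}$. By~\eqref{eq:down} we have $\mu_0(y)\le\varepsilon^mb(y)$. Since $\sum_y\mu_0(y)\le2Z$ and $\varepsilon^m\le L^{-6}$, we get $\|f_0\|^2\le2ZL^{-6}$. Lemma~\ref{lem:deg} gives $f_{i+1}\le Kf_iN$ entrywise, where $N$ is the matrix of the snapshot of $J$. Hence $\|f_i\|\le(K\lambda)^i\|f_0\|$ by Lemma~\ref{lem:norm}.

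Let $h(y)$ be the number of edges that have an arc leaving $y$ at some moment of $J$ after being touched in $J$. A pick at $y$ fails to be $J$-fresh with probability at most
\[
\chi(y):=\min\{1,\ 4LKh(y)/b(y)\}.
\]
There are $O(Z/p)$ touches in $J$, and each leaves its edge with arcs out of at most three nodes. Thus $\sum_yb(y)\chi(y)^2\le4LK\sum_yh(y)=O(L^3Z)$. By Cauchy--Schwarz, the mass of (b) is at most
\[
\sum_{i\ge0}\sum_y\mu_i(y)\chi(y)\ \le\ \sum_{i\ge0}\|f_i\|\cdot O\big(\sqrt{L^3Z}\big)\ =\ O(Z/L^{3/2}).
\]

The mass of success is therefore at least $4Z/L-Z/L^2-O(Z/L^{3/2})\ge3Z/L$. By Lemma~\ref{lem:conc}, at least $Z/L$ attempts succeed.
\end{proof}

\begin{lemma}\label{lem:deadline}
W.h.p., for every $d$, if rounds $1,\ldots,d$ are light, then no sleeping token has deadline at most $d$ at the end of round $d$.
\end{lemma}

\begin{proof}
Call a sleeping token \emph{urgent} if its deadline is at most $d$, and suppose that one remains at the end of round $d$. It fell asleep before round $d$, so it was urgent throughout that round. Let $t_0<d$ be the last round in which one of the $B$ waking iterations found no urgent token, or $t_0=0$ if there is no such round.

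The last such iteration leaves at most one urgent token. The later iterations of round $t_0$ wake urgent tokens, so they do not increase their number. Hence at most one token is urgent at the start of $I:=(t_0,d]$. All $B|I|$ waking iterations in $I$ wake urgent tokens. So at most $1+5LT|I|$ distinct tokens make attempts in $I$.

A token that falls asleep in $I$ with a $J$-fresh final stretch has $t>t_0$ and $t'\le2t_0-d$. Its deadline exceeds $d$, so it makes no further attempt in $I$. Thus each token succeeds at most once. But Lemma~\ref{lem:progress} gives at least $L^2T|I|>1+5LT|I|$ successes, a contradiction.
\end{proof}

\subsection{Audits}\label{sec:audit}

A \emph{window} is an interval of rounds of the form $(k2^i,(k+1)2^i]$. Fix a window $W$, and let $P$ be the matrix of its snapshot. A \emph{source} is an arc that occurs during $W$ as the first pick of a final stretch, and is $W$-fresh at that time. Different trips give different sources, because a picked edge is touched. Let $g_0$ be the indicator row vector of the sources, and let $g_i:=g_0P^i$. An arc $a$ is \emph{heavy} if
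\[
g_{2j}(a)\ \ge\ \tau:=\eta K^{-2j}.
\]

The \emph{audit} of $W$ runs during the $|W|$ rounds that follow $W$. In each of them it makes $\lceil B/\ell^4\rceil$ independent trials, described in Algorithm~\ref{alg:audit}. There we put $s:=2B|W|$ and $\Lambda:=\lambda^{1-j}$.

A \emph{forward walk} moves from an arc entering $y$ to each arc leaving $y$ with probability $1/b(y)$, and dies with the remaining probability. A \emph{backward walk} moves from an arc leaving $y$ to each arc entering $y$ in the same way. Their transition matrices are $P$ and its transpose. Both take place in the snapshot and touch nothing.

\begin{algorithm}[ht]
\caption{{\sf Trial}$(W)$}\label{alg:audit}
\begin{algorithmic}[1]
\STATE draw $q$ uniformly from $\{1,\ldots,s\}$; return unless attempt number $q$ of $W$ gave a source
\STATE from this source, walk forward $j$ times to an arc $a$; return if the walk dies
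\STATE from $a$, walk backward $j$ times; return unless the walk ends at a source
\FOR{$\Lambda$ iterations}
\STATE from $a$, walk forward $j$ times, and \emph{report} the last arc if the walk survives
\ENDFOR
\end{algorithmic}
\end{algorithm}

Suppose that a reported arc is the anchor of a $W$-fresh final stretch in $W$, and that the token of that trip has slept ever since. We then wake the token. It makes a complete trip if its node is overloaded, and it is discarded otherwise.

\begin{lemma}\label{lem:audit}
W.h.p., every audit reports all heavy arcs of its window, and in every round all audits together make $O(B/\ell^3)$ forward and backward walks.
\end{lemma}

\begin{proof}
A trial reaches a given arc $a$ in line 2 with probability $g_j(a)/s$. It then passes the test in line 3 with probability $g_j(a)$. By Lemma~\ref{lem:norm}, it reaches line 4 with total probability $\|g_j\|^2/s\le\Lambda^{-2}$.

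In any round there are $O(\ell)$ running audits, one for each window length, and hence $O(B/\ell^3)$ trials. By Lemma~\ref{lem:conc}, the number of walks made in line 5 is $\Lambda\cdot O(B/(\ell^3\Lambda^2)+\ell)$. This is $O(B/\ell^3)$, since $\Lambda\le K^{5j}\le B/\ell^4$.

Now let $x$ be a heavy arc. All entries of $P^j$ are at most $1/\Lambda$. So $\Lambda$ walks from $a$ report $x$ with probability $1-(1-P^j(a,x))^\Lambda\ge\Lambda P^j(a,x)/2$. A trial therefore reports $x$ with probability at least
\[
\frac{\Lambda}{2s}\sum_ag_j(a)^2P^j(a,x)\ \ge\ \frac{\Lambda}{2s}\Big(\sum_ag_j(a)P^j(a,x)\Big)^2\ \ge\ \frac{\Lambda\tau^2}{2s}.
\]
The first inequality uses Cauchy--Schwarz and $\sum_aP^j(a,x)\le1$. There are at least $B|W|/\ell^4$ independent trials, and
\[
\frac{B|W|}{\ell^4}\cdot\frac{\Lambda\tau^2}{2s}=\frac{K^{j-5}\eta^2}{4\ell^4}\ge\ell^2.
\]
So $x$ is missed with probability at most $e^{-\ell^2}$.
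\end{proof}

Call an arc of the snapshot \emph{quiet} for $W$ if it is not heavy, and it is the anchor of a $W$-fresh final stretch in $W$. The next lemma says that quiet arcs are as sparse as a random sample of rate $\eta$.

\begin{lemma}\label{lem:quiet}
Condition on the history before $W$, and let $F$ be a set of arcs of the snapshot. The probability that all arcs of $F$ are quiet for $W$ is at most $\eta^{|F|}$.
\end{lemma}

\begin{proof}
Let $a_1,a_2,\ldots$ be the sources in order of appearance, and put $w_q(a):=K^{2j}P^{2j}(a_q,a)$. Say that source $q$ \emph{hits} $a$ if its final stretch is $W$-fresh and has anchor $a$. Given the history up to the pick $a_q$, this has probability at most $w_q(a)$ by Lemma~\ref{lem:deg}. A source hits at most one arc. If $a$ is not heavy, then $\sum_qw_q(a)<\eta$.

Call $a$ \emph{done at time $q$} if it was hit by some source $q'\le q$ with $w_1(a)+\cdots+w_{q'}(a)\le\eta$. Let $y_q(a):=1$ in this case, and $y_q(a):=\max\{0,\eta-w_1(a)-\cdots-w_q(a)\}$ otherwise. Put $Y_q:=\prod_{a\in F}y_q(a)$. Then $Y_0=\eta^{|F|}$, and if all arcs of $F$ are quiet then the final value of $Y_q$ is $1$. So it suffices to show that $Y_q$ is a supermartingale.

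Condition on the history up to $a_q$, and let $F'$ consist of the arcs of $F$ that are not done at time $q-1$. For $a\in F'$ put $u(a):=y_{q-1}(a)-w_q(a)$. If some $u(a)$ is negative, then $Y_q=0$. Otherwise,
\[
\mathbb E[Y_q]\ \le\ \prod_{a\in F'}u(a)+\sum_{a\in F'}w_q(a)\prod_{a'\in F'\setminus\{a\}}u(a')\ \le\ \prod_{a\in F'}\big(u(a)+w_q(a)\big)\ =\ Y_{q-1}.\qedhere
\]
\end{proof}

\subsection{Runtime Analysis}

A window $W$ with last round $d$ is \emph{settled} at time $t$ if $d+|W|\le t$. Let $\mathcal C_t$ be the set of maximal settled windows. They partition the rounds $1,\ldots,t-1$. If $W\in\mathcal C_t$, then the window of length $2|W|$ that contains it is not settled, so $t-3|W|<d\le t-|W|$. Hence $\mathcal C_t$ has at most two windows of each length, and $|\mathcal C_t|=O(\ell)$.

A vertex is \emph{crowded} at time $t$ if at least $L$ trips put a token to sleep at it, where each of these trips lies in some $W\in\mathcal C_t$ and has a $W$-fresh final stretch with a quiet anchor.

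\begin{lemma}\label{lem:crowd}
W.h.p., for every $t$, every ball of radius $L-2$ in $G_{t+1}$ contains fewer than $\ell$ vertices that are crowded at time $t$.
\end{lemma}

\begin{proof}
The graphs $G_0,G_1,\ldots$ are fixed in advance. Name each arc by its edge and a number from $1$ to $12L$. Suppose that a token falls asleep at $v$ with a $W$-fresh final stretch. Then the edge of its anchor has an endpoint at distance at most one from $v$, in the graph at the start of $W$. So there is a fixed list of $O(\ell\cdot D^2L)\le D^3$ possible pairs (window, anchor) for $v$.

Different trips with fresh final stretches in the same window have different anchors. Hence, if $\ell$ given vertices are crowded, then there are $\ell L$ distinct quiet pairs, $L$ from each of their lists. Apply Lemma~\ref{lem:quiet} to the windows of $\mathcal C_t$ in chronological order. It shows that this has probability at most $(D^3\eta)^{\ell L}=D^{-\ell L}$.

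The ball has at most $D^{L-1}$ vertices. A union bound over its $\ell$-subsets gives probability at most $D^{-\ell}=n^{-\omega(1)}$.
\end{proof}

\begin{lemma}\label{lem:light}
W.h.p., all rounds are light.
\end{lemma}

\begin{proof}
A round has at most $2B$ launches, so by Lemma~\ref{lem:conc} it has at most $5B/p$ coin tosses. Its launched trips make at most $2BL$ picks. By Lemma~\ref{lem:trip}, it remains to show that every round has $O(B/\ell^3)$ complete trips. Lemma~\ref{lem:audit} gives this bound for the trips caused by audits.

Call a vertex \emph{blocked} if $L$ tokens sleep at it. The other complete trips follow launches that end at a blocked vertex. Call a launch \emph{safe} if, when it starts, at most $5B$ vertices within distance $L-2$ are blocked. At most $40\Delta L\le D$ arcs enter a main node, and the last pick of a surviving token has one of two possible numbers, both larger than $2j$. By Lemma~\ref{lem:trip}, a safe launch leaves its token at a blocked vertex with probability at most
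\[
5B\cdot2D\cdot K^{5-8j}=O(L^3DK^{-2j})\le\ell^{-3}.
\]
So by Lemma~\ref{lem:conc}, safe launches cause $O(B/\ell^3)$ complete trips in each round.

Assume that all the high probability events stated so far occur. We show that if rounds $1,\ldots,t$ are light, then all launches in round $t+1$ are safe. That round is then light, and the lemma follows by induction.

Consider a token that is asleep at some moment of round $t+1$, and fell asleep before round $t$. It fell asleep in some $W\in\mathcal C_t$, with last round $d$. If its final stretch were not $W$-fresh, its deadline would be at most $d+|W|\le t$, contradicting Lemma~\ref{lem:deadline}. If its anchor were heavy, the audit of $W$ would have woken it by round $t$. So its anchor is quiet.

Thus a blocked vertex is either crowded at time $t$, or holds a token that fell asleep in round $t$ or $t+1$. There are at most $4B$ such tokens. By Lemma~\ref{lem:crowd}, at most $\ell+4B\le5B$ vertices are blocked in any ball of radius $L-2$.
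\end{proof}

\begin{lemma}\label{lem:time}
W.h.p., every round takes $O(TL^6)$ time.
\end{lemma}

\begin{proof}
Each node $y$ stores its entering and leaving arcs in two arrays of size $b(y)$. A removed arc is replaced by the last one in the array. Then a pick, a move, or the insertion or deletion of an edge takes $O(L)$ time. A light round has $O(B/p)=O(TL^5)$ such operations.

Sleeping tokens are kept in $O(\ell)$ first-in first-out lists, one for each power of two in the definition of the deadline. Each list is sorted by deadline. A heap on the heads of the lists supports each operation in $O(\log\ell)=O(L)$ time.

For the audits, we keep the past values of all array cells, a record of each attempt, and the list of touches of each edge with pointers to these records. This costs a constant factor. A cell of a snapshot can then be read in $O(\ell)$ time. In the same time we can find the first touch of an edge in $W$, which tells us whether a given arc is a source or the anchor of a fresh stretch. By Lemma~\ref{lem:audit}, the audits take $O(B/\ell^3)\cdot O(j\ell)=O(T)$ time per round, apart from the complete trips already counted.
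\end{proof}

\subsection{Conclusion}\label{sec:concl}

\begin{theorem}\label{thm:small}
Suppose that $\alpha=O(\log n)$ and that all degrees stay at most $\ell^3$. For any fixed sequence of $\poly(n)$ updates, w.h.p.\ we can maintain an $O(\alpha)$-orientation with $O((\log\log n)^6)$ worst-case time per update.
\end{theorem}

\begin{proof}
Run round $t$ in the background during batch $t+1$, spending $O(L^6)$ time at each update. By Lemma~\ref{lem:time}, w.h.p.\ every round ends in time. Invariant~\ref{inv} holds after every single move, so the owners always define a $2\Delta$-orientation of the edges in the background structure.

An edge that the adversary deletes is removed from the output at once. The background structure keeps it until the round that handles this deletion.

A new edge is placed in a \emph{buffer}, where it stays until it is deleted or the background structure inserts it. The buffer is a subgraph of the current graph and has at most $2T$ edges. We give its non-isolated vertices names from a pool of size $4T$, releasing a name when its vertex becomes isolated. We orient the buffer using Lemma~\ref{lem:small} with $N=4T$. This adds $O(\alpha)$ to the out-degrees and $O(L^4)$ to the time for each edge that enters or leaves.
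\end{proof}

\section{An Algorithm for All Degrees}\label{sec:all}

\subsection{Reducing the Degree}

The next lemma orients some of the edges directly, so that the rest form a graph of small degree.

\begin{lemma}\label{lem:reduce}
For any fixed sequence of $\poly(n)$ updates with arboricity at most $\alpha$, we can maintain a partition of the edges into \emph{kept} and \emph{free} edges, together with an $O(\alpha)$-orientation of the kept edges. Each update takes $O(\log\log n)$ time and makes $O(\log\log n)$ updates to the graph of free edges. W.h.p., this graph always has maximum degree $O(\alpha\ell)$.
\end{lemma}

Each kept edge is kept by one of its endpoints and is directed out of it. A vertex keeps at most $\kappa:=16\delta$ edges. New edges are free. In this section, $\load(v)$ is the number of edges at $v$ that are not kept by their other endpoint. After each update we run Algorithm~\ref{alg:trade} exactly $2\rho+8$ times.

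\begin{algorithm}[ht]
\caption{{\sf Trade}}\label{alg:trade}
\begin{algorithmic}[1]
\STATE let $x$ be a vertex of maximum load; return if $\load(x)<2\kappa$
\STATE choose a uniformly random free edge $xu$
\STATE if $u$ keeps $\kappa$ edges, choose one of them, $ux'$, uniformly at random
\STATE let $u$ keep $xu$, and make $ux'$ free if it was chosen
\end{algorithmic}
\end{algorithm}

A trade lowers $\load(x)$ by one, raises $\load(x')$ by one if $x'$ exists, and changes no other load. It takes $O(1)$ time, using arrays of edges and buckets of vertices indexed by load.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
It suffices to bound the loads. Let $E_i:=\sum_v\max\{0,\load(v)-2\kappa i\}$, and let $M_i$ be the largest value that $E_i$ ever takes. Then $M_0\le n^2$. We show that w.h.p.
\begin{equation}\label{eq:rec}
M_i\le M_{i-1}/16+O(\ell)\qquad\text{for all }i\ge1.
\end{equation}
It follows that $M_\ell=O(\ell)$, so all loads are at most $2\kappa\ell+O(\ell)=O(\alpha\ell)$.

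Consider a moment at which $E_i>0$, and the period since the operation that last made $E_i$ positive. At the start of this period $E_i\le2$. Let the period contain $t$ updates and $R\ge(2\rho+8)(t-1)$ trades. Each of these trades starts at a vertex of load above $2\kappa i$, so it does not increase $E_i$. Hence $E_i\le2+2t$ at the end, and it remains to bound $t$.

Let $X$ be the set of vertices at which these trades start. A vertex of $X$ has load at least $2\kappa i$ after its last trade, and after that only deletions lower its load. Considering $E_{i-1}$ at the end of the period, we get
\[
2\kappa|X|\le M_{i-1}+2t.
\]
Call a trade \emph{inner} if $x'$ exists and lies in $X$, and \emph{outer} otherwise. The total load of $X$ starts at no more than $2\kappa i|X|+2$, and ends at no less than $2\kappa i|X|$ minus twice the number of deletions. An inner trade preserves it, an outer trade lowers it by one, and an insertion raises it by at most two. So there are at most $2+2t$ outer trades.

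Take the $\delta$-orientations of Lemma~\ref{lem:offline} for the updates of the period. A trade is \emph{unlucky} if they direct $xu$ out of $x$, or $ux'$ out of $u$. This has probability at most $2\delta/\kappa=1/8$. By Lemma~\ref{lem:conc} and a union bound over all periods, the number $R'$ of unlucky trades is at most $R/4+O(\ell)$.

Let $\Psi$ count the edges that the reference orientation directs out of a vertex of $X$, and that are kept by their other endpoint. Initially $\Psi\le\delta|X|$. Only unlucky trades and flips of the reference orientation can raise $\Psi$, each by at most one. Every inner trade that is not unlucky lowers $\Psi$ by one. Therefore
\[
R\ \le\ (2+2t)+R'+(\delta|X|+\rho t+R').
\]
Substituting the bounds on $R'$ and $|X|$ gives
\[
(\rho+4)(t-1)\ \le\ R/2\ \le\ (\rho+3)t+M_{i-1}/32+O(\ell).
\]
So $t\le M_{i-1}/32+O(\ell)$, which proves~\eqref{eq:rec}.
\end{proof}

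\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\alpha=O(\ell)$. Apply Lemma~\ref{lem:reduce}. W.h.p., the free edges form a graph of maximum degree $O(\ell^2)\le\ell^3$ and arboricity at most $\alpha$. Its updates depend only on the input and on the random choices of the trades. After conditioning on these choices, we may apply Theorem~\ref{thm:small} to it with independent randomness. Each input update causes $O(\log\log n)$ updates to this graph, so it takes $O((\log\log n)^7)$ time. The out-degrees of the kept and the free edges add up to $O(\alpha)$.

For $\alpha>\ell$ we use the standard random partition of the edges (see, e.g.,~\cite{GG24}). Assign each inserted edge independently and uniformly to one of $\lfloor\alpha/\ell\rfloor$ parts. Fix a moment and an $\alpha$-orientation of the graph at that moment. In each part, each vertex has expected out-degree at most $2\ell$, and so w.h.p.\ out-degree $O(\ell)$. A graph with a $d$-orientation has arboricity at most $2d$. Hence w.h.p.\ all parts have arboricity $O(\ell)$ at all times.

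Run the algorithm above on each part separately. An update affects only one part, and the total out-degree is $\lfloor\alpha/\ell\rfloor\cdot O(\ell)=O(\alpha)$. Each part initially allocates $\log^{O(1)}n$ words per vertex.
\end{proof}

\appendix

\section{Selected Applications}\label{app}

Both applications use known reductions. Neither feeds anything back to the orientation algorithm, so its input remains fixed in advance.

\paragraph{Maximal matching.}
We follow Neiman and Solomon~\cite{NS13}. Each vertex keeps a list of its unmatched incoming neighbors. A flip changes these lists in $O(1)$ time. When a vertex becomes matched or unmatched, it informs its $O(\alpha)$ outgoing neighbors. To find an unmatched neighbor, a vertex checks its list and then scans its outgoing edges.

An inserted edge joins the matching if both its endpoints are unmatched. When a matched edge is deleted, each endpoint in turn is matched to an unmatched neighbor, if it has one. This keeps the matching maximal, and it uses $O(1)$ searches and changes of status. Together with Theorem~\ref{thm:main}, this proves Theorem~\ref{thm:matching}.

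\paragraph{Matrix by vector multiplication.}
We follow~\cite{KKPS14}. Orient the graph of off-diagonal nonzeros of $A$, and let each vertex $v$ store the sum of $A_{vu}x_u$ over its incoming neighbors $u$. A flip, or a change to an entry of $A$, affects $O(1)$ of these sums. A change to $x_u$ affects the sums of the $O(\alpha)$ outgoing neighbors of $u$. To report $(Ax)_v$, we add to the stored sum the diagonal term and the terms of the outgoing neighbors of $v$. Together with Theorem~\ref{thm:main}, this proves Theorem~\ref{thm:matrix}.

\end{document}
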